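\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem*{assumptionB}{Assumption B}
\newtheorem*{assumptionO}{Assumption $\Omega$}
\newtheorem*{assumptionG}{Assumption G}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\jv}{\langle v\rangle}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Div}{div}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Stationary Boltzmann equation with large data]{On the Existence and Boundedness for the Stationary Boltzmann Equation in a Planar Domain with Large Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

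\begin{abstract}
We study plane flows of the stationary Boltzmann equation with the incoming boundary condition. The collision kernel is that of hard spheres, damped below an arbitrarily small relative speed. For every bounded Lipschitz domain in the plane, and for data of any size lying between two Gaussians and even in the third velocity component, we prove an a priori Gaussian bound and the existence of a bounded solution. The solution is classical if the domain is convex and the data are continuous. For undamped hard spheres, the same bound holds as long as the thermal speed of the gas stays away from zero.
\end{abstract}

\maketitle

\section{Introduction}

A steady plane flow of a rarefied gas is governed by the equation
\begin{equation}\label{BE}
w\cdot\nabla_x f=Q(f,f),\qquad (x,v)\in\Omega\times\R^3,
\end{equation}
where $\Omega\subset\R^2$ and the velocity is written as $v=(w,z)\in\R^2\times\R$. The collision operator is $Q(f,f)=Q^+(f,f)-\nu_ff$, with
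\begin{align*}
Q^+(F,G)(v)&:=\int_{\R^3}\int_{\mathbb S^2}B(|v-v_*|)F(v')G(v_*')\,d\sigma dv_*,\\
\nu_F(v)&:=\int_{\R^3}B(|v-v_*|)F(v_*)\,dv_*.
\end{align*}
Here $d\sigma$ is the uniform probability measure on $\mathbb S^2$, and
\[
v':=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v_*':=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .
\]
With $n$ the outward unit normal, we impose the incoming boundary condition
\begin{equation}\label{BC}
f=g\quad\text{on }\Gamma^-:=\{(x,v)\in\partial\Omega\times\R^3\mid n(x)\cdot w<0\}.
\end{equation}

In more than one space dimension, bounded stationary solutions have been obtained by perturbation. Solutions near a Maxwellian were constructed by Guiraud \cite{Gui} and by Esposito, Guo, Kim and Marra \cite{EGKM}; see \cite{Med} for a recent result. Large Knudsen numbers are treated in \cite{Mas}. The regularity theory has the same restriction. Chen and Kim \cite{CK} estimated derivatives near equilibrium for the diffuse reflection. For the incoming boundary condition, Chen, Hsia, Kawagoe and Su \cite{CHKS} found solutions with weighted gradient bounds when the domain is small and strictly convex and the data are close to a Maxwellian. The smallness of the domain, but not that of the data, was removed in \cite{CHK}.

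For large data, measure and $L^1$ solutions in a slab were found in \cite{ACI,AN1}. In higher dimensions, Arkeryd and Nouri \cite{AN2} obtained $L^1$ solutions after deleting the collisions that involve small velocities. Their compactness method gives no pointwise bound. For planar discrete velocity models, see \cite{CIS,AN3}. To our knowledge, no existence theorem for bounded solutions with arbitrary large data has been available for a continuous velocity Boltzmann equation in two or more space dimensions, with or without a truncation.

In this article we prove such a theorem in the plane. We consider kernels
\begin{equation}\label{kernel}
B(r)=r\chi(r),\qquad 0\le\chi\le1,\qquad \chi(r)=1\ \text{ for }r\ge\eta,
\end{equation}
where $\chi$ is measurable and $\eta>0$ is arbitrary. The hard sphere kernel is $\chi\equiv1$. Our assumptions are as follows.

\begin{assumptionB}
There is a constant $C_0$ such that $\chi(r)\le C_0r^4$ for all $r>0$.
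\end{assumptionB}

\begin{assumptionO}
The domain $\Omega\subset\R^2$ is bounded and Lipschitz.
\end{assumptionO}

\begin{assumptionG}
The function $g$ is Borel on $\partial\Omega\times\R^3$ and even in $z$, and for some $K\ge1$,
\[
K^{-1}e^{-K|v|^2}\le g(x,v)\le Ke^{-|v|^2/K}.
\]
\end{assumptionG}

We write $\jv:=(1+|v|^2)^{1/2}$ and $M(v):=e^{-|v|^2}$, and we set
\begin{align*}
&\tau_{x,v}:=\inf\{s>0\mid x-sw\notin\Omega\},\qquad q(x,v):=x-\tau_{x,v}w,\\
&W_\beta(v):=\jv^{-4}e^{-\beta|v|^2},\qquad |F|_{\infty,\beta}:=\esssup_{v}|F(v)|/W_\beta(v),\\
&\|f\|_{\infty,\beta}:=\esssup_{x\in\Omega}|f(x,\cdot)|_{\infty,\beta},\qquad L^\infty_\beta:=\{f\mid\|f\|_{\infty,\beta}<\infty\}.
\end{align*}

\begin{definition}
A solution of \eqref{BE}--\eqref{BC} is a nonnegative function $f$, even in $z$, which belongs to $L^\infty_\beta$ for some $\beta>0$ and satisfies, for a.e.\ $(x,v)$,
\begin{equation}\label{mild}
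\begin{split}
f(x,v)={}&g(q(x,v),v)\,e^{-\int_0^{\tau_{x,v}}\nu_f(x-sw,v)\,ds}\\
&+\int_0^{\tau_{x,v}}Q^+(f,f)(x-sw,v)\,e^{-\int_0^s\nu_f(x-s'w,v)\,ds'}\,ds .
\end{split}
\end{equation}
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
Suppose \eqref{kernel} and \textbf{Assumptions B, $\Omega$ and G}. There are constants $\beta_0,C>0$, depending only on $\Omega$, $K$, $\eta$ and $C_0$, such that:
\begin{enumerate}
\item[(i)] The problem \eqref{BE}--\eqref{BC} has a solution in $L^\infty_{\beta_0}$.
\item[(ii)] For $0<\beta\le\beta_0$, every solution in $L^\infty_\beta$ satisfies $\|f\|_{\infty,\beta}\le C$.
\end{enumerate}
If moreover $\Omega$ is convex and $g$ is continuous, then every solution is continuous in $\Omega\times\R^3$ and satisfies \eqref{BE} at every point.
\end{theorem}

\begin{remark}
The data may be local Maxwellians with any bounded in-plane velocity, and any density and temperature bounded above and below. The size of $\Omega$ is arbitrary, so every Knudsen number is covered. An admissible kernel is $\chi=\mathbf 1_{[\eta,\infty)}$, that is, hard spheres without the collisions of relative speed less than $\eta$. Cutoffs at small relative speed are also used in the large data theory of the time dependent equation in one space dimension \cite{Cer,BCP}.
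\end{remark}

For undamped hard spheres, the proof isolates a single obstruction. We define the minimal thermal speed of a solution by
\[
\vartheta(f):=\essinf_{x\in\Omega}\frac{\iint|v-v_*|f(x,v)f(x,v_*)\,dvdv_*}{\iint f(x,v)f(x,v_*)\,dvdv_*}.
\]

\begin{theorem}\label{mainHS}
Let $\chi\equiv1$, and suppose \textbf{Assumptions $\Omega$ and G}.
\begin{enumerate}
\item[(i)] For each $\vartheta_0>0$, Theorem \ref{main}(ii) holds for the solutions with $\vartheta(f)\ge\vartheta_0$, with $\beta_0$ and $C$ depending only on $\Omega$, $K$ and $\vartheta_0$.
\item[(ii)] Either \eqref{BE}--\eqref{BC} has a solution, or there are solutions $f_j$ with data $(1-s_j)M+s_jg$, $0\le s_j\le1$, such that $\vartheta(f_j)\to0$.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not exclude the second alternative, so the existence result for $\chi\equiv1$ remains conditional. The proof uses in an essential way that $x$ is two dimensional. We make no claim about uniqueness or about bounds for derivatives.
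\end{remark}

The proof consists of three lemmas, of which the first is the main one. In all of them we suppose \eqref{kernel} and \textbf{Assumptions $\Omega$ and G}. We put $m_k(x):=\int\jv^kf(x,v)\,dv$ and $\rho:=m_0$.

\begin{lemma}\label{lem:moment}
Under the hypotheses of Theorem \ref{main} or of Theorem \ref{mainHS}(i), every solution satisfies $m_4\le C_1$ a.e., where $C_1$ depends only on the quantities listed there.
\end{lemma}

\begin{lemma}\label{lem:gauss}
There are $\beta_0\in(0,1/(2K)]$ and $C$, depending only on $\Omega$, $K$, $\eta$ and $C_1$, such that every solution in $L^\infty_\beta$, $0<\beta\le\beta_0$, with $m_4\le C_1$ satisfies $\|f\|_{\infty,\beta}\le C$.
\end{lemma}

\begin{lemma}\label{lem:exist}
Let $0<\beta\le1/(2K)$. Suppose that the solutions in $L^\infty_\beta$ with data $(1-s)M+sg$, $0\le s\le1$, form a bounded subset of $L^\infty_\beta$. Then \eqref{BE}--\eqref{BC} has a solution in $L^\infty_\beta$.
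\end{lemma}

The idea behind Lemma \ref{lem:moment} is as follows. In the plane, the total collision rate is invariant under the scaling $f\mapsto\mu f(\mu x,v)$ of the equation. It is bounded by the determinant of the stress tensor and the entropy dissipation. A potential estimate shows that the density can be large only if a definite amount of collisions concentrates in a small disc. However, collisions scatter particles over a wide range of directions, so few particles enter a well chosen small disc. By conservation of mass and energy, few particles leave it. The pressure on its boundary is then too weak to confine the collisions.

Several ingredients are known. The determinant estimate is the stationary form of the interaction functional of Bony \cite{Bon} and Cercignani \cite{Cer}, and it is a case of Serre's compensated integrability \cite{Ser}. Its combination with the entropy dissipation is an idea from the one dimensional evolution problem, where strong solutions were obtained by Biryuk, Craig and Panferov \cite{BCP}. The use of the entropy dissipation in stationary problems follows \cite{AN2}. We also use Povzner's inequality \cite{Pov}, Carleman's estimates of the gain term \cite{Car}, a Gaussian comparison in the spirit of \cite{GPV}, and a form of Lions' compactness theorem \cite{Lio}. The main new step is the exclusion of concentration, including the control of large velocities, in Sections \ref{sec:large} and \ref{sec:conc}.

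Section \ref{sec:pre} collects preliminary estimates. Lemma \ref{lem:moment} is proved in Section \ref{sec:moment}. Section \ref{sec:exist} contains the proofs of the other two lemmas and of the theorems. Continuity is proved in the appendix.

\section{Preliminary estimates}\label{sec:pre}

We write $a\lesssim b$ if $a\le Cb$ with $C$ depending only on $\Omega$, $K$, $\eta$, and $C_0$ or $\vartheta_0$. In particular, $C$ is independent of $f$ and $\beta$. We abbreviate $f_*=f(v_*)$, $f'=f(v')$, $f_*'=f(v_*')$, and
\[
u:=v-v_*,\qquad\lambda:=(1+|v|^2+|v_*|^2)^{1/2},\qquad\chi=\chi(|u|).
\]
By conservation of energy, $\langle v'\rangle\le\lambda$. For $0\le k\le4$ we define
\[
\Phi_k:=\iint\chi\lambda^kff_*\,dvdv_*.
\]

\subsection{Estimates for the gain term}

We shall use the weak form
\begin{equation}\label{weak}
\int\psi\,Q^+(f,f)\,dv=\iint\chi|u|ff_*\int_{\mathbb S^2}\psi(v')\,d\sigma\,dvdv_*.
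\end{equation}
For a unit vector $\xi\in\R^3$, the quantity $v'\cdot\xi$ is uniformly distributed on an interval of length $|u|$ as $\sigma$ varies. Hence, for every interval $J$,
\begin{equation}\label{arch}
|u|\int_{\mathbb S^2}\mathbf 1_{\{v'\cdot\xi\in J\}}\,d\sigma\le\min\{|u|,|J|\},
\end{equation}
and the same holds for $v_*'$.

Let $Q_1^+$ be the gain term for $\chi\equiv1$, so that $|Q^+(F,G)|\le Q_1^+(|F|,|G|)$. The measure $\pi^{-1}\delta((v-a)\cdot(v-b))\,dv$ is $|a-b|$ times the uniform probability on the sphere with diameter $[a,b]$. This gives Carleman's formulas
\begin{equation}\label{carl}
\begin{split}
Q_1^+(F,G)(v)&=\frac1\pi\iint F(a)G(b)\,\delta((v-a)\cdot(v-b))\,dadb\\
&=\frac1\pi\int\frac{F(a)}{|v-a|}\int_{\Pi_{v,a}}G\,dS\,da,
\end{split}
\end{equation}
where $\Pi_{v,a}$ is the plane through $v$ orthogonal to $v-a$.

\begin{lemma}\label{lem:Linf}
If $F,G\in L^1\cap L^2(\R^3)$, then $Q^+(F,G)$ is continuous and
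\[
\|Q^+(F,G)\|_{L^\infty}\lesssim(\|F\|_{L^1}\|G\|_{L^1})^{1/3}(\|F\|_{L^2}\|G\|_{L^2})^{2/3}.
\]
\end{lemma}

\begin{proof}
Let $Y(t,v):=\iint F(a)G(b)e^{it(v-a)\cdot(v-b)}\,dadb$. Plancherel's theorem in $b$ gives
\begin{equation}\label{osc}
|Y(t,v)|\le\min\big\{\|F\|_{L^1}\|G\|_{L^1},\ (2\pi/|t|)^{3/2}\|F\|_{L^2}\|G\|_{L^2}\big\}.
\end{equation}
Replace $\delta$ in \eqref{carl} by a Gaussian approximate identity, written as a Fourier integral, and pass to the limit. We get
\begin{equation}\label{four}
Q_1^+(F,G)(v)=\frac1{2\pi^2}\int_\R Y(t,v)\,dt.
\end{equation}
Integrating \eqref{osc} proves the bound for $Q_1^+$, and hence for $Q^+$. If $F,G\in C_c(\R^3)$, continuity follows from the substitution $v_*=v-u$ and dominated convergence. The general case follows by approximation.
\end{proof}

\begin{lemma}\label{lem:plane}
Let $f\ge0$ satisfy $|f|_{\infty,\beta}<\infty$ for some $\beta>0$. For every plane $\Pi\subset\R^3$,
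\[
\int_\Pi\jv^kQ^+(f,f)\,dS\le\Phi_k.
\]
\end{lemma}

\begin{proof}
By \eqref{weak} and \eqref{arch}, the integral of $\jv^kQ^+(f,f)$ over the $\varepsilon$-neighborhood of $\Pi$ is at most $2\varepsilon\Phi_k$. Divide by $2\varepsilon$, and use the continuity of $Q^+(f,f)$ and Fatou's lemma.
\end{proof}

For Gaussian weights we introduce
\[
|F|_{2,\beta}:=\|\jv^2e^{\beta|v|^2}F\|_{L^2},\qquad\gamma(F):=|\jv^{-1}Q_1^+(F,F)|_{\infty,\beta}.
\]
Note that $|F|_{2,\beta}\lesssim|F|_{\infty,\beta}$.

\begin{lemma}\label{lem:gainG}
Let $\beta>0$, $F\ge0$ and $|F|_{\infty,\beta}<\infty$. Then
\begin{align}
Q_1^+(F,F)(v)&\lesssim\frac1{\beta\jv}|F|_{2,\beta}|F|_{\infty,\beta}W_\beta(v),\label{G1}\\
\gamma(F)&\lesssim\beta^{-3/5}|F|_{2,\beta}^{7/5}|F|_{\infty,\beta}^{3/5}.\label{G2}
\end{align}
If $F_j\ge0$, $\sup_j|F_j|_{\infty,\beta}<\infty$ and $F_j\rightharpoonup F$ in $L^2$, then $\gamma(F_j)\to\gamma(F)$.
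\end{lemma}

\begin{proof}
One of $|v'|$ and $|v_*'|$ is at least $|v|/\sqrt2$. By symmetry,
\[
Q_1^+(F,F)(v)\le8|F|_{\infty,\beta}\jv^{-4}Q_1^+(F,e^{-\beta|\cdot|^2})(v).
\]
The vectors $v$ and $a$ have the same component orthogonal to $v-a$. Hence the squared distance from $\Pi_{v,a}$ to the origin is at least $|v|^2-|a|^2$. By \eqref{carl} and the Cauchy--Schwarz inequality,
\begin{align*}
Q_1^+(F,e^{-\beta|\cdot|^2})(v)&\le\frac{e^{-\beta|v|^2}}\beta\int\frac{F(a)e^{\beta|a|^2}}{|v-a|}\,da\\
&\le\frac{e^{-\beta|v|^2}}\beta|F|_{2,\beta}\Big(\int\frac{da}{\langle a\rangle^4|v-a|^2}\Big)^{1/2}.
\end{align*}
The last factor is $\lesssim\jv^{-1}$, which proves \eqref{G1}. Next, Lemma \ref{lem:Linf} gives
\[
e^{\beta|v|^2}Q_1^+(F,F)\le Q_1^+(e^{\beta|\cdot|^2}F,e^{\beta|\cdot|^2}F)\lesssim|F|_{2,\beta}^2.
\]
Thus $Q_1^+(F,F)/(\jv W_\beta)$ is bounded both by $C\beta^{-1}\jv^{-2}|F|_{2,\beta}|F|_{\infty,\beta}$ and by $C\jv^3|F|_{2,\beta}^2$. The geometric mean with weights $3/5$ and $2/5$ is \eqref{G2}.

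For the last claim, let $Y_j$ be the function $Y$ associated with $(F_j,F_j)$. For each $t$, the $Y_j(t,\cdot)$ are equicontinuous and converge pointwise, hence locally uniformly. By \eqref{osc} and \eqref{four}, $Q_1^+(F_j,F_j)\to Q_1^+(F,F)$ locally uniformly. Large $|v|$ is controlled by \eqref{G1}.
\end{proof}

\subsection{Estimates along characteristics}

A solution is Lipschitz along almost every segment of direction $w$. Integrating along these segments, we obtain boundary values and Green's formula. These are valid on $\Omega$ and, for a.e.\ $r$, on
\[
\Omega_r(x_0):=\{x\in\Omega\mid|x-x_0|<r\}.
\]
Formula \eqref{mild} shows that $f>0$ a.e.\ and that
\begin{equation}\label{maxp}
f(x,v)\le\max\Big\{Ke^{-|v|^2/K},\ \esssup_{y\in\Omega}\frac{Q^+(f,f)(y,v)}{\nu_f(y,v)}\Big\}.
\end{equation}

Let $\Pi(x)$ be the half plane $\{(sx,z)\mid s>0,\ z\in\R\}$. For $H\ge0$, polar coordinates in $w$ and the substitution $y=x-sw$ give
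\begin{equation}\label{polar}
\int_{\R^3}\int_0^{\tau_{x,v}}H(x-sw,v)\,dsdv\le\int_\Omega\frac1{|x-y|}\int_{\Pi(x-y)}H(y,v)\,dS(v)\,dy.
\end{equation}
We write $I\phi(x):=\int_\Omega\phi(y)|x-y|^{-1}dy$. Dropping the exponentials in \eqref{mild} and using \eqref{polar} and Lemma \ref{lem:plane}, we obtain the following potential estimate.

\begin{lemma}\label{lem:pot}
Every solution satisfies $m_k\le C+I\Phi_k$ a.e.\ for $0\le k\le4$, where $C\lesssim1$.
\end{lemma}

The lower bound on $g$ yields a lower bound on the collision frequency.

\begin{lemma}\label{lem:lower}
Let $g$ satisfy \textbf{Assumption G}, and let $f\in L^\infty_\beta$ satisfy $f(x,v)\ge g(q(x,v),v)e^{-K_0\jv\tau_{x,v}}$. Then $\nu_f\ge c(K_0)\jv$, where $c(K_0)>0$ depends only on $\Omega$, $K$, $\eta$ and $K_0$.
\end{lemma}

\begin{proof}
On $S:=\{\eta+1\le|w|\le\eta+2,\ |z|\le1\}$ we have $\tau_{x,v}\le\diam(\Omega)$, so $f$ is bounded below there. Given $v$, at least half of the points $v_*\in S$ satisfy $v\cdot v_*\le0$. For these, $|u|^2\ge|v|^2+(\eta+1)^2$, and hence $B(|u|)\ge\jv$.
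\end{proof}

\subsection{An estimate for positive tensors}

The next lemma is a case of \cite{Ser}. We include an elementary proof.

\begin{lemma}\label{lem:serre}
Let $T$ be a bounded, compactly supported field of positive semidefinite symmetric matrices on $\R^2$. If $\mu=\Div T$ is a measure of total variation $\|\mu\|$, then $\int\det T\,dx\lesssim\|\mu\|^2$.
\end{lemma}

\begin{proof}
After mollification we may assume that $T$ is smooth. Set
\[
\psi_i:=\int_{-\infty}^{x_1}T_{i2}(s,x_2)\,ds,\qquad\omega_i:=\int_{-\infty}^{x_1}\mu_i(s,x_2)\,ds=T_{i1}+\partial_2\psi_i.
\]
Integrating $\mu_2$ and $\mu_1$ over half planes gives $\int_\R T_{22}\,dx_1\le\|\mu\|$ and $\int_\R T_{11}\,dx_2\le\|\mu\|$. Since $T_{22}\ge0$, we get $|\psi_2|\le\|\mu\|$. Integrating $\mu_1$ over a quadrant and using $T_{11}\ge0$, we get $|\psi_1|\le2\|\mu\|$. If $T_1,T_2$ are the rows of $T$, then
\[
\Div(\psi_2T_1-\psi_1T_2)=2\det T+\psi_2\mu_1-\psi_1\mu_2+\omega_2T_{12}-\omega_1T_{22}.
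\]
The left hand side has integral zero. Moreover,
\[
\int\omega_jT_{i2}\,dx=\int\mu_j(x)\big(\psi_i(+\infty,x_2)-\psi_i(x)\big)\,dx,
\]
which is bounded by $4\|\mu\|^2$ in absolute value. The lemma follows.
\end{proof}

\section{Estimates for the moments}\label{sec:moment}

In this section, $f$ is a solution as in Lemma \ref{lem:moment}. We introduce the stress tensor, the collision rates and the entropy dissipation:
\begin{align*}
T&:=\int w\otimes w\,f\,dv,\qquad P:=\operatorname{tr}T,\\
R&:=\iint B(|u|)ff_*\,dvdv_*,\qquad\widetilde R:=\iint\min\{B(|u|),|u|^4\}ff_*\,dvdv_*,\\
D&:=\frac14\iiint B(|u|)(ff_*-f'f_*')\log\frac{ff_*}{f'f_*'}\,d\sigma dvdv_*.
\end{align*}
\textbf{Assumption B}, or the hypothesis $\vartheta(f)\ge\vartheta_0$, is used only through the pointwise inequalities
\begin{equation}\label{warm}
R\lesssim\widetilde R,\qquad\Phi_0\lesssim\rho^{2/5}R^{4/5}.
\end{equation}
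Under \textbf{Assumption B}, we have $B(r)\lesssim r^4$ and $\chi\lesssim B^{4/5}$, so \eqref{warm} follows from H\"older's inequality. If $\chi\equiv1$ and $\vartheta(f)\ge\vartheta_0$, then $\Phi_0=\rho^2\le R/\vartheta_0$, which gives the second inequality. In that case the pairs with $|u|\le\vartheta_0/2$ contribute at most $R/2$ to $R$, which gives the first one.

\subsection{Conservation laws and entropy}

\begin{lemma}\label{lem:global}
For all $y\in\Omega$ and $r>0$,
\[
\int_{\partial\Omega}\int|w\cdot n|\jv^2f\lesssim1,\qquad\int_\Omega D\,dx\lesssim1,\qquad\int_{\Omega_r(y)}P\,dx\lesssim r.
\]
\end{lemma}

\begin{proof}
The outgoing and incoming fluxes of mass and energy are equal. This gives the first bound.

Let $h(f):=f\log(f/M)-f+M\ge0$, so that $w\cdot\nabla_xh(f)=Q(f,f)\log(f/M)$. The functions $h(f)$ and $\nu_ff\log(f/M)$ are bounded by Gaussians, and so is the positive part of $Q^+(f,f)\log(f/M)$. By the equation, the last function is therefore integrable. The usual symmetrization is then justified, and it gives
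\begin{equation}\label{Hthm}
\int_\Omega D\,dx=-\int_{\partial\Omega}\int(w\cdot n)h(f)\le\int_{\Gamma^-}|w\cdot n|h(g)\lesssim1.
\end{equation}

Finally, let $\varphi(x):=(r^2+|x-y|^2)^{1/2}$. This function is convex, $|\nabla\varphi|\le1$, and $\nabla^2\varphi\ge(3r)^{-1}\mathrm{Id}$ for $|x-y|<r$. By conservation of momentum, $\int_\Omega T:\nabla^2\varphi=\int_{\partial\Omega}Tn\cdot\nabla\varphi\lesssim1$.
\end{proof}

\begin{lemma}\label{lem:rate}
For every $H>1$ we have
\begin{equation}\label{RdetT}
R\lesssim H\det T+\frac D{\log H}\quad\text{a.e.\ in }\Omega.
\end{equation}
Consequently, $\int_\Omega R\,dx\lesssim1$.
\end{lemma}

\begin{proof}
Fix $x$, and let $\xi_1,\xi_2\in\R^2$ be orthonormal eigenvectors of $T(x)$. Then
\[
\det T=\iint(w\cdot\xi_1)^2(w_*\cdot\xi_2)^2ff_*\,dvdv_*.
\]
Let $\mathcal G$ be the set of $(v,v_*,\sigma)$ with $|w'\cdot\xi_1|\ge|u|/8$ and $|w_*'\cdot\xi_2|\ge|u|/8$. By \eqref{arch}, for each pair $(v,v_*)$ at least half of the $\sigma$ belong to $\mathcal G$. On $\mathcal G$ we have $|u|^4\le8^4(w'\cdot\xi_1)^2(w_*'\cdot\xi_2)^2$. We apply the inequality
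\[
a\le Hb+\frac{(a-b)\log(a/b)}{\log H}\qquad(a,b>0)
\]
with $a=ff_*$ and $b=f'f_*'$, and exchange the pre- and post-collisional variables in the first term. This gives
\[
\tfrac12\widetilde R\le\iiint_{\mathcal G}\min\{B,|u|^4\}ff_*\le8^4H\det T+\frac{4D}{\log H}.
\]
Now \eqref{RdetT} follows from \eqref{warm}.

The divergence of $T\mathbf 1_\Omega$ is the measure $-Tn$ on $\partial\Omega$. Lemmas \ref{lem:serre} and \ref{lem:global} give $\int_\Omega\det T\lesssim1$, and we take $H=2$.
\end{proof}

\subsection{Large velocities}\label{sec:large}

We set
\[
A:=3+\esssup_\Omega m_4,\qquad\cL:=\log A,\qquad E_k:=\int_\Omega\Phi_k\,dx.
\]
These quantities are finite, and our goal is to prove $A\lesssim1$. We first show that $E_k$ grows at most like a small power of $\cL$.

\begin{lemma}\label{lem:E}
For $0\le k\le4$ we have $E_k\lesssim\cL^{\frac13+\frac k2}$.
\end{lemma}

\begin{proof}
By H\"older's inequality it suffices to treat $k=0$ and $k=4$.

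We split the kernel of $I\Phi_0$ at $|x-y|=A^{-2}$. The near part is $\lesssim1$, since $\Phi_0\le\rho^2\le A^2$. The far part of the kernel has $L^2$ norm $\lesssim\cL^{1/2}$. Lemma \ref{lem:pot} therefore gives $\|\rho\|_{L^2}\lesssim(1+E_0)\cL^{1/2}$. By \eqref{warm} and Lemma \ref{lem:rate},
\[
E_0\lesssim\|\rho\|_{L^2}^{2/5}\|R\|_{L^1}^{4/5}\lesssim(1+E_0)^{2/5}\cL^{1/5}.
\]
Hence $E_0\lesssim\cL^{1/3}$.

To estimate $E_4$, we consider
\[
\Psi(v,v_*):=|u|\int_{\mathbb S^2}\big(|v'|^3+|v_*'|^3-|v|^3-|v_*|^3\big)\,d\sigma.
\]
This function is continuous and homogeneous of degree four. When $v_*=0$, the quantity $|v'|^2$ is uniformly distributed on $[0,|v|^2]$, so $\Psi(v,0)=-|v|^4/5$. Thus there is an absolute constant $\varepsilon\in(0,1)$ such that
\begin{equation}\label{povz}
\Psi\le-|v|^4/10\quad\text{if }|v_*|\le\varepsilon|v|,\qquad\text{while }\Psi\lesssim\lambda^4\text{ everywhere}.
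\end{equation}
Let $N\ge1+2\eta$ and $0<\delta\le1/2$. We divide the pairs with $|v_*|\le|v|$ into four classes:
\begin{enumerate}
\item $|v|\le N$;
\item $|v|>N$ and $|w|\le\delta|v|$;
\item $|v|>N$, $|w|>\delta|v|$ and $|v_*|>\varepsilon|v|$;
\item $|v|>N$, $|w|>\delta|v|$ and $|v_*|\le\varepsilon|v|$.
\end{enumerate}
Let $Z_i$ be the integral of $\chi\lambda^4ff_*$ over $x\in\Omega$ and the $i$-th class. Then $E_4=2(Z_1+Z_2+Z_3+Z_4)$ and $Z_1\le9N^4E_0$. In the last three classes, $\lambda^4\le9|v|^4$.

For any $0\le\psi(v)\le|v|^3$, Green's formula gives
\begin{equation}\label{green}
\int_\Omega\int\psi\,Q(f,f)\,dvdx\ge-\int_{\Gamma^-}|w\cdot n|\psi g\ge-C,\qquad C\lesssim1.
\end{equation}
For $\psi=|v|^3$, the left hand side equals $\frac12\int_\Omega\iint\chi\Psi ff_*$. By \eqref{povz},
\[
Z_4\lesssim1+Z_1+Z_2+Z_3.
\]

Next we take $\psi=|v|^3\mathbf 1_{\{|v|>N,\ |w|\le\delta|v|\}}$. On its support, $|z|\ge|v|/2\ge\eta$. Since $f$ is even in $z$, half of the mass satisfies $zz_*\le0$, and hence $\nu_f\ge\rho|v|/4$ there. If $\psi(v')\ne0$, then the first component of $v'$ lies in $[-\delta\lambda,\delta\lambda]$. So \eqref{weak} and \eqref{arch} give $\int\psi Q^+(f,f)\,dv\le2\delta\Phi_4$. By \eqref{green},
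\[
Z_2\lesssim\int_\Omega\int\psi\,\nu_ff\,dvdx\lesssim1+\delta E_4.
\]

In the third class, $|v|^4\le\delta^{-2}\varepsilon^{-4}N^{-2}|w|^2|v_*|^4$. Using Lemmas \ref{lem:pot} and \ref{lem:global} and the symmetry of $I$, we get
\[
Z_3\lesssim\frac1{\delta^2N^2}\int_\Omega Pm_4\,dx\lesssim\frac1{\delta^2N^2}\Big(1+E_4\sup_\Omega IP\Big).
\]
In $IP$, the disc of radius $1/A$ contributes at most $2\pi$, since $P\le A$. By Lemma \ref{lem:global}, each of the $O(\cL)$ remaining dyadic annuli contributes $O(1)$. Hence $IP\lesssim\cL$.

Altogether,
\[
E_4\lesssim1+N^4E_0+\delta E_4+\delta^{-2}N^{-2}(1+\cL E_4).
\]
We choose $\delta$ small, and then $N^2$ equal to a large multiple of $\cL$. This gives $E_4\lesssim1+\cL^2E_0\lesssim\cL^{7/3}$.
\end{proof}

\subsection{Exclusion of concentration}\label{sec:conc}

\begin{lemma}\label{lem:conc}
For every $x_0\in\Omega$ and $r_0:=A^{-1/2}$,
\[
\int_{\Omega_{r_0}(x_0)}R\,dx\lesssim\frac1{\log\cL}.
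\]
\end{lemma}

\begin{proof}
Write $\Omega_r=\Omega_r(x_0)$ for $0<r\le1$. For $k=0,2$, let
\[
J_k(r):=\int_{\partial\Omega_r}\int_{w\cdot n<0}|w\cdot n||v|^kf
\]
be the incoming fluxes of mass and energy. For a.e.\ $r$ they equal the outgoing ones. By the Cauchy--Schwarz inequality, $\Div(T\mathbf 1_{\Omega_r})$ has total variation at most $2(J_0J_2)^{1/2}$. Hence Lemma \ref{lem:serre} gives
\begin{equation}\label{locdet}
\int_{\Omega_r}\det T\,dx\lesssim J_0(r)J_2(r).
\end{equation}

We now estimate $J_k$. The part of $\partial\Omega$ in the disc has length $\lesssim r$, so it contributes $O(r)$. On the circle $|x-x_0|=r$ we use \eqref{mild} without the exponentials. The term containing $g$ again contributes $O(r)$.

In the remaining term we substitute $y=x-sw$. For fixed $v$, this map is injective on the incoming half of the circle times $\{s>0\}$, and its Jacobian is $|w\cdot n|$. Its image consists of points $y$ outside the disc whose forward ray meets the disc. For these points, $|w\cdot\xi|\le|w|r/|y-x_0|$, where $\xi\in\R^2$ is a unit vector orthogonal to $y-x_0$. Therefore \eqref{weak} and \eqref{arch} yield
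\[
J_k(r)\lesssim r+\int_{\Omega\setminus\Omega_r}\iint\chi\lambda^k\min\Big\{|u|,\frac{\lambda r}{|y-x_0|}\Big\}f(y,v)f(y,v_*)\,dvdv_*dy.
\]

For $k=2$ we bound the minimum by its second entry. For $k=0$ we bound it by $|u|^{9/10}(\lambda r/|y-x_0|)^{1/10}$. We integrate with respect to $dr/r$, noting that $\int_0^d(r/d)^\theta\,dr/r=1/\theta$. By H\"older's inequality and Lemmas \ref{lem:rate} and \ref{lem:E},
\begin{align*}
\int_0^1J_0(r)\,\frac{dr}r&\lesssim1+\|R\|_{L^1}^{9/10}E_1^{1/10}\lesssim\cL^{1/12},\\
\int_0^1J_2(r)\,\frac{dr}r&\lesssim1+E_3\lesssim\cL^{11/6}.
\end{align*}
It follows that $\int_0^1(J_0J_2)^{1/2}\,dr/r\lesssim\cL^{23/24}$. On the other hand, $\int_{r_0}^1dr/r=\cL/2$. So there is $r\in[r_0,1]$ for which \eqref{locdet} holds and $J_0(r)J_2(r)\lesssim\cL^{-1/12}$. We integrate \eqref{RdetT} over $\Omega_r$ with $H=\cL^{1/24}$ and use Lemma \ref{lem:global}. The result is
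\[
\int_{\Omega_r}R\,dx\lesssim\cL^{-1/24}+\frac1{\log\cL}\lesssim\frac1{\log\cL}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:moment}]
Let $\bar\rho:=\esssup\rho$, $\ell:=1/(16\pi\bar\rho)$ and $r_0=A^{-1/2}$. We split the integral $I\Phi_0(x)$ into the regions $|x-y|<\ell$, $\ell\le|x-y|<r_0$ and $|x-y|\ge r_0$. The first region contributes at most $2\pi\ell\bar\rho^2=\bar\rho/8$.

In the other two regions we use $\Phi_0\lesssim\bar\rho^{2/5}R^{4/5}$, H\"older's inequality, and
\[
\Big(\int_{|y|>s}|y|^{-5}dy\Big)^{1/5}\lesssim s^{-3/5}.
\]
By Lemmas \ref{lem:pot}, \ref{lem:rate} and \ref{lem:conc},
\[
\bar\rho\lesssim1+(\log\cL)^{-4/5}\bar\rho+\bar\rho^{2/5}r_0^{-3/5}.
\]
If $A$ exceeds a suitable constant, the second term can be absorbed, and we get $\bar\rho\lesssim A^{1/2}$.

Since $\Phi_4\le4\rho m_4$, splitting $I\Phi_4$ at $|x-y|=\ell$ gives
\[
m_4\le C+\tfrac12\esssup m_4+E_4/\ell.
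\]
Therefore $A\lesssim1+\bar\rho E_4\lesssim A^{1/2}(\log A)^{7/3}$, which bounds $A$.
\end{proof}

\section{Pointwise estimates and existence}\label{sec:exist}

\subsection{The Gaussian bound}

\begin{proof}[Proof of Lemma \ref{lem:gauss}]
In this proof, constants depend only on $\Omega$, $K$, $\eta$ and $C_1$. Since $|v-v_*|\le\jv\langle v_*\rangle$, we have $\nu_f\le C_1\jv$. By \eqref{mild} and Lemma \ref{lem:lower}, $\nu_f\gtrsim\jv$.

Let $N(b):=\|f\|_{\infty,b}$ for $0\le b\le\beta$, and let $F:=\jv^4f$. Since $\jv\le\langle v'\rangle\langle v_*'\rangle$, Lemma \ref{lem:Linf} gives
\[
\jv^4Q^+(f,f)\le Q^+(F,F)\lesssim\|F\|_{L^1_v}^{4/3}\|F\|_{L^\infty_v}^{2/3}\lesssim N(0)^{2/3}.
\]
By \eqref{maxp}, $N(0)\lesssim1+N(0)^{2/3}$. Hence $N(0)\lesssim1$.

Now suppose that $0<b\le\min\{\beta,1/(2K)\}$ and $b^{1/4}N(b)\le1$. Splitting at $b|v|^2=1$, we find
\[
|f(x,\cdot)|_{2,b}^2\lesssim N(0)^2+N(b)^2\int_{b|v|^2>1}\jv^{-4}dv\lesssim1+b^{1/2}N(b)^2\lesssim1.
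\]
By \eqref{G1}, there is $C_2\lesssim1$ such that
\[
\frac{Q^+(f,f)}{\nu_f}\le\frac{C_2N(b)}{b\jv^2}W_b.
\]
Where $b|v|^2\ge2C_2$, \eqref{maxp} gives $f/W_b\le\max\{C,N(b)/2\}$ with $C\lesssim1$. Elsewhere, $f/W_b\le e^{2C_2}N(0)$. Thus $N(b)\le N_0$ for a constant $N_0\lesssim1$ independent of $b$. We may assume that $N(0)\le N_0$.

Set $\beta_0:=\min\{1/(2K),(2N_0)^{-4}\}$. For $b\le\beta\le\beta_0$, we have shown that $N(b)\le2N_0$ implies $N(b)\le N_0$. The function $N$ is finite, convex and lower semicontinuous on $[0,\beta]$, hence continuous. Therefore $N(\beta)\le N_0$.
\end{proof}

\subsection{The fixed point argument}

We use the velocity averaging lemma \cite{GLPS} in the following form. If $f_j$ and $w\cdot\nabla_xf_j$ are bounded in $L^2(\Omega\times\R^3)$ and $\psi\in C_c(\R^3)$, then the sequence $\int f_j\psi\,dv$ is relatively compact in $L^2_{\rm loc}(\Omega)$.

\begin{proof}[Proof of Lemma \ref{lem:exist}]
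In this proof, constants may depend on $\beta$ and on the assumed bound, and we write $W=W_\beta$. For $0\le t\le2$, let
\[
\kappa_t:=\min\{t,1\},\qquad g_t:=M+(t-1)_+(g-M).
\]
Each $g_t$ satisfies \textbf{Assumption G} with the same $K$. Let $(P_t)$ be the problem \eqref{BE}--\eqref{BC} with $Q$ replaced by $\kappa_tQ$ and $g$ by $g_t$. For $0<t\le1$, the argument for \eqref{Hthm} gives $D=0$. Then $Q(f,f)=0$, and so $f=M$. We define
\[
\gamma_f(x):=\gamma(f(x,\cdot)),\qquad\cN(f):=\|\gamma_f\|_{L^6(\Omega)}.
\]
By the hypothesis and \eqref{G2}, there is $N_1$ such that $\cN(f)\le N_1$ for all solutions $f\in L^\infty_\beta$ of $(P_t)$, $0<t\le2$. In particular, $\cN(M)\le N_1$.

For constants $c_1,K_1,K_2,K_3>0$ to be chosen, let $\mathcal C$ be the set of functions $f$, even in $z$, such that
\[
0\le f\le K_2W,\qquad\esssup_x|f(x,\cdot)|_{2,\beta}\le K_1,\qquad|w\cdot\nabla_xf|\le K_3\jv W.
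\]
This set is convex, and it is compact and metrizable in the weak topology of $L^2$. For $f\in\mathcal C$, put
\[
t(f):=2\min\{1,(N_1+1-\cN(f))_+\},\qquad n_f:=\max\{\nu_f,c_1\jv\}.
\]
Let $\mathcal Tf:=F$ be the solution, given by integration along characteristics, of
\[
w\cdot\nabla_xF+\kappa_tn_fF=\kappa_tQ^+(f,f),\qquad F|_{\Gamma^-}=g_t,\qquad t=t(f).
\]

We choose the constants so that $M\in\mathcal C$ and $\mathcal T(\mathcal C)\subset\mathcal C$. If $t(f)=0$, then $F=M$. Otherwise $\|\gamma_f\|_{L^6}\le N_1+1$, and
\begin{equation}\label{FW}
\frac FW\le C+\int_0^{\tau_{x,v}}\kappa_t\jv e^{-\kappa_tc_1\jv s}\gamma_f(x-sw)\,ds.
\end{equation}
Dropping the exponential and using \eqref{polar}, we obtain
\begin{equation}\label{K0}
\int\jv F\,dv\le C+CI\gamma_f\le K_0,
\end{equation}
where $K_0$ is independent of $c_1,K_1,K_2,K_3$. We set $c_1:=\min\{K_0,c(K_0)\}$, with $c(K_0)$ from Lemma \ref{lem:lower}.

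Next, the Cauchy--Schwarz inequality in \eqref{FW} gives
\[
(F/W)^2\le C+2c_1^{-1}\jv\int_0^{\tau_{x,v}}\gamma_f^2(x-sw)\,ds.
\]
The function $\jv^{-3}$ is integrable on planes, and $|x|^{-1}\in L^{3/2}_{\rm loc}(\R^2)$. So \eqref{polar} yields
\[
|F(x,\cdot)|_{2,\beta}^2=\int\jv^{-4}(F/W)^2dv\le C+Cc_1^{-1}I(\gamma_f^2)\le K_1^2
\]
for a suitable $K_1$. By \eqref{FW} and \eqref{G2},
\[
F/W\le C+Cc_1^{-1}K_1^{7/5}K_2^{3/5}\le K_2
\]
if $K_2$ is large. Finally, the equation for $F$ determines $K_3$.

We check that $\mathcal T$ is weakly continuous. Let $f_j\rightharpoonup f$ in $\mathcal C$. We apply the averaging lemma to a countable dense family of $\psi$. Along a subsequence, $f_j(x,\cdot)\rightharpoonup f(x,\cdot)$ for a.e.\ $x$. By Lemma \ref{lem:gainG} and dominated convergence, $t(f_j)\to t(f)$. Moreover, $n_{f_j}\to n_f$ a.e., and $Q^+(f_j,f_j)\rightharpoonup Q^+(f,f)$ by \eqref{weak}. In the integral formula for $\mathcal Tf_j$, the exponential factors converge boundedly a.e., and the gain terms converge weakly. Hence $\mathcal Tf_j\rightharpoonup\mathcal Tf$.

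By the Schauder--Tychonoff theorem, $\mathcal T$ has a fixed point $f\in\mathcal C$. If $t(f)=0$, then $f=M$, which contradicts $t(M)=2$. Thus $t(f)>0$, and \eqref{K0} gives $n_f\le K_0\jv$. Lemma \ref{lem:lower} then shows that $\nu_f\ge c_1\jv$, that is, $n_f=\nu_f$. So $f$ solves $(P_{t(f)})$. Consequently $\cN(f)\le N_1$ and $t(f)=2$, which means that $f$ solves \eqref{BE}--\eqref{BC}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{mainHS}]
Lemmas \ref{lem:moment} and \ref{lem:gauss} give Theorem \ref{main}(ii) and Theorem \ref{mainHS}(i). These bounds apply with the same constants to all the data $(1-s)M+sg$, $0\le s\le1$. Theorem \ref{main}(i) thus follows from Lemma \ref{lem:exist} with $\beta=\beta_0$. The continuity statement is Proposition \ref{prop:cont} below.

If the second alternative in Theorem \ref{mainHS}(ii) fails, then $\vartheta(f)$ has a positive lower bound over all solutions with these data. Theorem \ref{mainHS}(i) and Lemma \ref{lem:exist} then give a solution.
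\end{proof}

\appendix

\section{Continuity in a convex domain}

\begin{proposition}\label{prop:cont}
Suppose \eqref{kernel} and \textbf{Assumptions $\Omega$ and G}. If $\Omega$ is convex and $g$ is continuous, then every solution has a representative which is continuous in $\Omega\times\R^3$ and satisfies \eqref{BE} everywhere, where $w\cdot\nabla_x$ is the directional derivative.
\end{proposition}

\begin{proof}
Here constants may depend on $f$. We may assume $f\in L^\infty_\beta$ with $\beta\le1/(2K)$. Lemmas \ref{lem:gainG} and \ref{lem:lower} give $G:=Q^+(f,f)\le C\jv W_\beta$ and $c\jv\le\nu_f\le C\jv$. Extend $G$ and $\nu_f$ by zero for $x\notin\Omega$. Both are continuous in $v$.

By convexity, $\tau_{x,v}$ and $q(x,v)$ are continuous for $x\in\Omega$ and $w\ne0$, and the integrals up to $\tau_{x,v}$ in \eqref{mild} may be extended to $\infty$. For every $x\in\Omega$, the right hand side of \eqref{mild} defines $\bar f(x,v)\le CW_\beta$ for a.e.\ $v$, and $\bar f=f$ a.e.

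Let $V$ be a compact subset of $\{w\neq0\}$, and set
\[
\omega_h(y):=\sup_{v\in V}\big(|G(y+h,v)-G(y,v)|+|\nu_f(y+h,v)-\nu_f(y,v)|\big).
\]
Translations are continuous in $L^3(\R^2;C(V))$, so $\|\omega_h\|_{L^3}\to0$ as $h\to0$. The change of variables in \eqref{polar} gives
\begin{align*}
\int_V|\bar f(x+h,v)-\bar f(x,v)|\,dv\le{}&\int_V|g(q(x+h,v),v)-g(q(x,v),v)|\,dv\\
&+C_V\int_{\R^2}\frac{\omega_h(y)}{|x-y|}\,dy,
\end{align*}
and both terms tend to zero. In view of the Gaussian bound, $x\mapsto\jv\bar f(x,\cdot)$ is continuous with values in $L^1\cap L^2$. By Lemma \ref{lem:Linf}, $Q^+(\bar f,\bar f)$ is continuous in $\Omega\times\R^3$, and so is $\nu_{\bar f}$.

Insert these continuous functions in the right hand side of \eqref{mild}. This defines a representative $f$ which is continuous for $w\ne0$ and, for each $x$, agrees with $\bar f(x,\cdot)$ a.e. As $w\to0$ we have $\tau_{x,v}\to\infty$, locally uniformly in $x$. Since $\nu_f\ge c$, the representative extends continuously to $w=0$ with the value $Q^+(f,f)/\nu_f$. Differentiating \eqref{mild} along characteristics gives \eqref{BE} for $w\ne0$. For $w=0$, both sides of \eqref{BE} vanish.
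\end{proof}

\end{document}
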